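\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathbb P}
\newcommand{\q}{\mathbb Q}
\newcommand{\z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\dd}{\mathbb D}
\newcommand{\bdd}{\overline{\mathbb D}}
\newcommand{\db}{\bar\partial}
\newcommand{\arco}{\operatorname{Arc}^{\circ}}
\newcommand{\arcs}{\operatorname{Arc}^{*}}
\newcommand{\topo}{\operatorname{Top}^{\circ}}
\newcommand{\soft}{\operatorname{Soft}}
\newcommand{\rat}{\operatorname{Rat}}
\newcommand{\map}{\operatorname{Map}}
\newcommand{\sing}{\operatorname{Sing}}

\begin{document}

\title{Long arcs on log terminal singularities}
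\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Nash proposed to read the geometry of a singularity from the arcs passing through it \cite{Nash}. Koll\'ar and N\'emethi \cite{KN} brought topology into this program by using holomorphic maps of the closed disk: the boundary of such an arc is a loop in the link. For \emph{short} arcs, which meet the singular point only once, they proved that the free homotopy class of this loop determines the connected component of the arc, on normal surfaces and on isolated quotient singularities. For \emph{long} arcs, which may return to the singular point, they left the same question open even for surfaces; see \cite[Sec.~11]{KN} and \cite[Sec.~9]{FP}.

We determine the entire weak homotopy type of the space of long arcs for log terminal singularities of every dimension. For an isolated singularity it is that of the free loop space of the link. This is a case of an h-principle that holds on every open subset of a variety with log terminal singularities, isolated or not.

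\section{The h-principle for long arcs}

\begin{defn}[Arc spaces]\label{arc.defn}
Varieties are irreducible and quasi-projective over $\C$. Let $X$ be a variety, $Z\subsetneq X$ a Zariski closed subset containing $\sing X$, and $\Omega\subset X$ a Euclidean open subset. Set $U:=\Omega\setminus Z$.

An \emph{arc} is a map $f:\bdd\to\Omega$ that is holomorphic near the closed unit disk. We use three spaces, all with the topology of uniform convergence.
\begin{enumerate}
\item $\arco(Z\subset\Omega)$ consists of the \emph{long arcs}, those with $f(\partial\bdd)\subset U$.
\item $\arcs(Z\subset\Omega)$ consists of the \emph{nondegenerate arcs}, those with $f(\bdd)\not\subset Z$.
\item $\topo(Z\subset\Omega)$ consists of all continuous maps $(\bdd,\partial\bdd)\to(\Omega,U)$.
\end{enumerate}
We say that $X$ is of \emph{klt type} if $(X,\Delta)$ is Kawamata log terminal for some effective $\q$-divisor $\Delta$. For the language of birational geometry we follow \cite{Kol13}.
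\end{defn}

The main theorem is the following.

\begin{thm}\label{main.thm}
Assume that $X$ is of klt type and $Z$ has codimension $\geq 2$. Then, for every open subset $\Omega\subset X$, the inclusion
$$
\arco(Z\subset\Omega)\to\topo(Z\subset\Omega)
$$
is a weak homotopy equivalence.
\end{thm}

No stabilization is involved, and $\Omega$ may be Kobayashi hyperbolic. If $\Omega$ is contractible then taking boundary values identifies $\topo(Z\subset\Omega)$, up to homotopy, with the free loop space $\map(\s^1,U)$. Since isolated analytic singularities are algebraic \cite{Art69}, we get the following.

\begin{cor}\label{loop.cor}
Let $(0\in X)$ be an isolated log terminal singularity of dimension $\geq 2$, with link $L$ and conical neighborhood $\Omega$. Then
$$
\arco(0\in\Omega)\to\map\bigl(\s^1,\Omega\setminus\{0\}\bigr)\simeq\map(\s^1,L)
$$
is a weak homotopy equivalence. In particular,
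\begin{enumerate}
\item the winding number map $\pi_0\bigl(\arco(0\in\Omega)\bigr)\to\pi_1(L)/(\mbox{\rm conj})$ is a bijection,
\item for $i\geq2$, the $i$th homotopy group of the component of the constant arcs is $\pi_i(L)\oplus\pi_{i+1}(L)$. \qed
\end{enumerate}
\end{cor}

Part (1) answers the question of Koll\'ar and N\'emethi for these singularities, in all dimensions. The number of components is finite by \cite{Bra}.

It was also conjectured in \cite[Sec.~11]{KN} that the homeomorphism type of $\arco(0\in\Omega)$ is the same for all contractible Stein neighborhoods $\Omega$. Theorem \ref{main.thm} shows that the weak homotopy type depends only on $\Omega\setminus\{0\}$, but the latter can vary.

\begin{cor}\label{stein.cor}
The origin of $\C^3/\{\pm1\}$ has contractible Stein neighborhoods $\Omega_0,\Omega_1$ such that $\arco(0\in\Omega_0)$ has 2 connected components and $\arco(0\in\Omega_1)$ has 3.
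\end{cor}

\begin{exmp}\label{basic.exmp}
For $0\in\C^n$ with $n\geq 2$, a long arc is a monic polynomial with $m$ zeros in $\dd$ times an arc in $\C^n\setminus\{0\}$. For fixed $m$ these form a stratum of complex codimension $m(n-1)$ that is homotopy equivalent to $\s^{2n-1}$. Correspondingly, the homology of $\map(\s^1,\s^{2n-1})$ is a sum of copies of $H_*(\s^{2n-1})$ shifted by $2m(n-1)$.

Both assumptions of Theorem \ref{main.thm} are needed. For $0\in\C$, no arc has negative winding number. The cone over a smooth plane cubic $E$ is log canonical. Every long arc on it projects to a disk in $E$, so a loop that is essential in $E$ bounds no arc.
\end{exmp}

\begin{say}[The method of the proof]
Long arcs can be joined along their boundaries, so they behave like a monoid. We call an arc \emph{invertible} if joining with it is a weak equivalence; see Definition \ref{inv.defn}. A group completion argument gives a criterion that is valid for arbitrary singularities.
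\end{say}

\begin{thm}\label{crit.thm}
Let $X$ be affine and assume that every long arc in $\Omega$ is invertible.
\begin{enumerate}
\item If the center map $\arcs(Z\subset\Omega)\to\Omega$, $f\mapsto f(0)$, is a weak equivalence then so is $\arco(Z\subset\Omega)\to\topo(Z\subset\Omega)$.
\item The converse holds if $\Omega$ is contractible and $U$ is connected.
\end{enumerate}
\end{thm}

The singularities enter when we check the two hypotheses.

\begin{thm}\label{nondeg.thm}
If $X$ is affine and of klt type then the center map $\arcs(Z\subset\Omega)\to\Omega$ is a weak equivalence.
\end{thm}

\begin{thm}\label{inv.thm}
If $X$ is affine and of klt type, and $Z$ has codimension $\geq2$, then every long arc in $\Omega$ is invertible.
\end{thm}

The space of all arcs retracts onto the constant ones, but this retraction leaves $\arcs(Z\subset\Omega)$. If we follow it on a resolution, a family of arcs converges to a family of rational curves in the fibers. So we have to show that the space of all rational curves in a fiber is acyclic. The minimal model program reduces this to smooth rationally connected varieties. For these we prove the h-principle on the affine cone directly and then apply Theorem \ref{crit.thm} in the reverse direction.

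\begin{say}[Earlier work]
For complex manifolds, Dharmasena and Poletsky \cite{DP} made the connected components of the space of based disks into a semigroup and compared it with $\pi_2(\Omega,U)$. Lempert \cite[Thm.~4.1]{Lem} proved a fibration theorem for disks in Stein manifolds with boundary in a shell. Our group completion argument follows the pattern of Segal's work on rational functions \cite{Seg}. Beraldo \cite{Ber} recently proved a stable form of Segal's theorem for smooth projective rationally connected targets. All of these concern smooth spaces.

Section \ref{sec.cones} uses the idea of approximating by grafting rational curves, due to Gournay \cite{Gou} and developed in \cite{DGX,Ber}. Its consequence, Corollary \ref{poly.cor}, is an analog for rationally connected varieties of Gaitsgory's contractibility theorem \cite{Gai}. The use of the minimal model program in Section \ref{sec.rat} is modeled on the study of dual complexes in \cite{dFKX}; see \cite{Bur} for a related formalism. Theorem \ref{inv.thm} depends on the recent theorem of Z.~Xu \cite{Xu} and Chen--Tseng \cite{CT}, quoted as Theorem \ref{xu.thm}. From them we also take the idea of treating the exceptional divisors one at a time.
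\end{say}

\begin{say}[Description of the sections]
Section \ref{sec.soft} replaces arcs by maps that are holomorphic only near $Z$. These can be cut and glued, which gives Theorem \ref{crit.thm} in Section \ref{sec.cut}. Cones over rationally connected varieties are treated in Section \ref{sec.cones} and fibers of resolutions in Section \ref{sec.rat}. Theorems \ref{nondeg.thm} and \ref{inv.thm} are proved in Sections \ref{sec.nondeg} and \ref{sec.inv}. Section \ref{sec.end} completes the proofs of Theorem \ref{main.thm} and Corollary \ref{stein.cor}, and Section \ref{sec.prob} lists some problems.

In Sections \ref{sec.soft}--\ref{sec.inv} the variety $X$ is affine. We identify topological spaces with their singular complexes. Families are indexed by a point $s$ of a compact polyhedron $T$, and $t$ is the coordinate on the source.
\end{say}

\section{Soft arcs}\label{sec.soft}

\begin{defn}[Soft families]\label{soft.defn}
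Let $K\subset\C$ be a closed Jordan domain or a segment. A continuous map $u:T\times K\to\Omega$ is a \emph{soft family} if
\begin{enumerate}
\item each $u_s^{-1}(Z)$ is finite (its points are called \emph{special}), and
\item near every point of $u^{-1}(Z)$, the map $u$ extends to a neighborhood in $T\times\C$ as a continuous map that is holomorphic in $t$.
\end{enumerate}
For a closed subset $C\subset K$, let $\soft(K;C)$ be the Kan complex whose simplices are the soft families, indexed by a simplex, without special points on $C$. For a Jordan domain $K$, a vertex of $\soft(K;\partial K)$ is a \emph{soft disk}.

A Riemann map identifies $\soft(K;\partial K)$ with $\soft(\bdd;\partial\bdd)$. By Rad\'o's theorem this identification varies continuously with the parametrized curve $\partial K$.

The extensions in (2) are unique, so they patch. Together with the Tietze theorem this shows that a soft family on a segment extends to a soft family on a neighborhood of the segment. The germ of the extension can be prescribed over a subpolyhedron of $T$.
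\end{defn}

\begin{say}[Sprays]\label{spray.say}
Choose algebraic vector fields $\theta_1,\dots,\theta_m$ on $X$ that vanish along $Z$ and span the tangent space at every other point. Let $\varphi(w,x)$ be the composite of their flows with times $w\in\C^m$. It is defined for $x$ in a compact set and $w$ small, and it preserves $Z$ and its complement. For $x$ in a compact subset of $U$ and $w$ small, $\partial_w\varphi$ is surjective and has a smooth right inverse $\rho(w,x)$. Sprays of this kind are a standard tool for curves in singular spaces; see \cite{DF}.
\end{say}

\begin{lem}\label{dbar.lem}
Let $u$ be a soft family on $\bdd$ that is $C^1$ in $t\in\dd$, with $\db u$ bounded and continuous. Let $O_s\subset\dd$ be open sets whose characteristic functions $\mathbf 1_{O_s}$ vary continuously in $L^4$. Let $A(s,t,x)\in T_xX$ be continuous, $C^1$ in $x$, defined for $x$ within a fixed distance of $u_s(t)$, and zero unless $(s,t)$ lies in a fixed compact set disjoint from $u^{-1}(Z)$.

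If $\|\db u_s\|_{L^4(O_s)}$, $A$ and its $x$-derivative are uniformly small enough, then there is a small continuous $w:T\times\bdd\to\C^m$ such that $\tilde u:=\varphi(w,u)$ satisfies
$$
\db\tilde u=A(s,t,\tilde u)\quad\mbox{on } O_s.
$$
The families $\varphi(\theta w,u)$, $0\leq\theta\leq 1$, are soft and have the same special points as $u$. If $\db u_s=0$ and $A(s,\cdot,\cdot)=0$ then $w_s=0$.
\end{lem}

Proof. It is enough to solve
$$
\db w=\mathbf 1_{O_s}\cdot\rho(w,u)\Bigl(A\bigl(s,t,\varphi(w,u)\bigr)-\partial_x\varphi(w,u)\,\db u\Bigr).
$$
The right side is supported where $u$ lies in a fixed compact subset of $U$. As a map from a small ball in $C^0(\bdd)^m$ to $L^4(\dd)^m$, it is small and has a small Lipschitz constant. The Cauchy transform is a right inverse of $\db$ and is bounded from $L^4$ to $C^0$. So the composite is a contraction, and its fixed point depends continuously on $s$. Near the special points $\db w=0$, which gives softness. \qed

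\medskip

The next result is in the spirit of the soft Oka principle of \cite{FS}.

\begin{prop}\label{soft.prop}
The following natural maps are weak equivalences.
\begin{enumerate}
\item $\arco(Z\subset\Omega)\to\soft(\bdd;\partial\bdd)$.
\item $\arcs(Z\subset\Omega)\to\soft\bigl([0,\frac12];\emptyset\bigr)$.
\end{enumerate}
\end{prop}

Proof. Let $u$ be a soft family that comes from a family of arcs over a subpolyhedron $T_0\subset T$. We deform it to a family of arcs, through arcs over $T_0$. Since we can rescale $t$, we may allow arcs that are only continuous along $\partial\bdd$.

(1) After rescaling, $u$ is defined on a slightly larger disk. Convolve it in $t$ with a radial mollifier of small support. This changes nothing near the special points or over $T_0$. Elsewhere the values stay near a compact subset of the manifold $U$, and we project them back to $U$. So we may assume that $u$ is smooth in $t$.

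Next we shrink the disk to a domain of small area without losing special points. Fix $\epsilon>0$. Given $s_0\in T$, let $q$ be a monic polynomial whose zeros are $0$ and the special points of $u_{s_0}$. Choose $\eta>0$ such that $\{|q|^2\leq\eta\}$ lies in $\dd$ and has area $<\epsilon$. Let $\kappa$ be a smooth function that vanishes on $[0,\eta]$ and has $\kappa',\kappa''>0$ beyond $\eta$. For $s$ near $s_0$, the vector field $-\nabla\kappa(|q|^2)$
\begin{itemize}
\item points inward along $\partial\bdd$,
\item vanishes at $0$ and at the special points of $u_s$, and
\item has divergence $\leq0$, and $<0$ outside a set of area $<\epsilon$.
\end{itemize}
A partition of unity on $T$ gives a continuous family of vector fields $\nu_s$ with these three properties.

Let $D_{s,\tau}$ be the image of $\bdd$ under the time $\tau$ flow of $\nu_s$. These domains decrease, and the derivative of their area is $\int_{D_{s,\tau}}\operatorname{div}\nu_s$. Hence $\operatorname{div}\nu_s=0$ almost everywhere on $\bigcap_\tau D_{s,\tau}$, and this intersection has area $<\epsilon$. By compactness there is a $\tau_1$ such that every $D_{s,\tau_1}$ has area $<\epsilon$. Composing $u_s$ with the Riemann maps of $D_{s,\tau}$, normalized at $0$, gives a deformation of $u$. If $\epsilon$ is small, Lemma \ref{dbar.lem} with $A=0$ and $O_s=\operatorname{int}D_{s,\tau_1}$ completes it.

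(2) Extend $u$ to a disk around $0$ and smooth it as above. Apply Lemma \ref{dbar.lem} with $O_s$ a very small disk around $0$, and rescale. \qed

\section{Cutting and gluing}\label{sec.cut}

\begin{say}[Strips]\label{strip.say}
Let $J$ be either a point, with $\partial J=\emptyset$, or the interval $[0,1]$. For a compact interval $I$ and a finite set of \emph{cuts} $F\subset I$, view $I\times J$ as a subset of $\C$ and set
$$
S(I;F):=\soft\bigl(I\times J;\ (I\times\partial J)\cup(F\times J)\bigr).
$$
Set $P:=\map(J,U)\simeq U$. A compact family has no special points near a cut, so it can be modified there at will. This gives the first two of the following properties.
\begin{enumerate}
\item If an end point of $I$ is a cut, restriction to that end is a fibration $S(I;F)\to P$. Likewise $\soft(K;\partial K)\to\map(\partial K,U)$ is a fibration.
\item An interior cut presents $S(I;F)$ as the fiber product over $P$ of the corresponding spaces for the two halves.
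\item $S([a,b];\{b\})\to P$ is a weak equivalence. Indeed, we can translate a map to the left, filling in with copies of its right end. The same holds for $S([a,b];\{a\})$.
\end{enumerate}
For $a>0$ and $\gamma\in P$, let $M_a(\gamma)\subset S([0,a];\{0,a\})$ consist of the maps whose right end is $\gamma$. Using (1) and the conformal identifications of the sets $[0,a]\times J$, we see that these are the fibers of one fibration over the space of pairs $(a,\gamma)$.

Let $0<a'<a$ and let $m\in S([a',a];\{a',a\})$ have ends $\gamma',\gamma$. Gluing with $m$ defines
$$
r_m:M_{a'}(\gamma')\to M_a(\gamma).
$$
This is a continuous family of maps between fibers. So the existence of a left, or of a right, homotopy inverse of $r_m$ is unchanged when $(a',a,m)$ is deformed.

If $m$ has no special points then letting $a$ decrease to $a'$ shows that $r_m$ is a fiber transport, hence a weak equivalence. For the same reason, attaching a fixed collar without special points induces a weak equivalence of the spaces of soft disks with prescribed boundary values.

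If $J$ is a point then every $m$ can be deformed to a map without special points: extend it to a neighborhood and translate in the imaginary direction. In this case $r_m$ is always a weak equivalence.
\end{say}

\begin{defn}\label{inv.defn}
Take $J=[0,1]$. A soft disk $m$ is \emph{invertible} if, after identifying its domain conformally with some $[a',a]\times J$, the map $r_m$ is a weak equivalence.

The choices form a connected set, so this depends only on the component of $\soft(\bdd;\partial\bdd)$ containing $m$. By Proposition \ref{soft.prop}, if all long arcs are invertible then so are all soft disks.

The map $r_m$ covers a homotopy equivalence of the spaces of boundary values. So gluing with an invertible disk also induces weak equivalences of the spaces of soft disks with all boundary values prescribed.
\end{defn}

\begin{lem}\label{germ.lem}
A soft disk is invertible iff its restrictions to small disks around its special points are all invertible.
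\end{lem}

Proof. Suppose that a cut divides $m$ into $m_1$ and $m_2$. Then $r_m=r_{m_2}\circ r_{m_1}$, so $m$ is invertible if both pieces are. If $m$ is invertible then $r_{m_1}$ has a left homotopy inverse and $r_{m_2}$ has a right one. Rotating the rectangle by $\pi$ exchanges the roles of the pieces, so both are invertible.

After a small deformation, cuts divide $m$ into pieces with at most one special point. A piece with one special point can be shrunk to a small disk around it. \qed

\begin{prop}\label{square.prop}
Assume that $J$ is a point or that all soft disks are invertible. Then the following square of inclusions is homotopy cartesian.
$$
\begin{array}{ccc}
S([0,1];\{0,1\})&\to&S([0,1];\{0\})\\
\downarrow&&\downarrow\\
S([0,1];\{1\})&\to&S([0,1];\emptyset)
\end{array}
$$
\end{prop}

Proof. For finite $F\subset(0,1]$ set $B_F:=S([0,1];F)$ and $E_F:=S([0,1];F\cup\{0\})$. Each member of a family admits a cut, and this is also a cut for the nearby members. As for an open cover of a space \cite{DI}, subdivision of simplices shows that $B_\emptyset$ is the homotopy colimit of the $B_F$ with $F\neq\emptyset$. The same holds for $E_\emptyset$.

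Let $a=\min F$. By (\ref{strip.say}.1--3), the homotopy fiber of $E_F\to B_F$ over $u$ is $M_a(\gamma)$, where $\gamma$ is the restriction of $u$ to $\{a\}\times J$. Let $F'\supset F$ have minimum $a'$ and take $u\in B_{F'}$. The induced map of homotopy fibers is the identity if $a'=a$. Otherwise it is $r_m$, where $m$ is the restriction of $u$ to $[a',a]\times J$. In both cases it is a weak equivalence.

By Puppe's theorem \cite{Pup}, if a map of diagrams induces equivalences between all homotopy fibers, then these are also the homotopy fibers of the map of homotopy colimits. Taking $F=\{1\}$ gives the claim. \qed

\begin{say}[Proof of Theorem \ref{crit.thm}]
Write $S_0$ for $S$ if $J$ is a point and $S_1$ if $J=[0,1]$. We first show that restriction to the left side of the square,
$$
S_1([0,1];\emptyset)\to\soft(J;\partial J)\cong S_0([0,1];\{0,1\}),
$$
is a weak equivalence. For $0<\epsilon<1$, both $S_1([0,1];\emptyset)$ and $S_1([0,\epsilon];\emptyset)$ are the homotopy colimits of their subspaces with cuts $\emptyset\neq F\subset(0,\epsilon)$. By (\ref{strip.say}.1--3), restriction is a weak equivalence on these subspaces, hence on the whole. The direct limit for $\epsilon\to0$ is equivalent to $\soft(J;\partial J)$ by the extension property in Definition \ref{soft.defn}.

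Now apply Proposition \ref{square.prop} twice, together with Proposition \ref{soft.prop} and (\ref{strip.say}.3). Writing $R:=\arcs(Z\subset\Omega)$, we get
$$
\arco(Z\subset\Omega)\simeq U\times^h_BU\quad\mbox{where}\quad B:=U\times^h_RU.
$$
The same squares for continuous maps are homotopy cartesian by the definition of the homotopy fiber product. They give
$$
\topo(Z\subset\Omega)\simeq U\times^h_{B'}U\quad\mbox{where}\quad B':=U\times^h_\Omega U.
$$
These are compatible with forgetting softness, which proves (1).

In (2), the spaces $R$, $B$ and $B'$ are connected, since every element can be deformed to a constant map with value in $U$. By assumption $U\to B$ and $U\to B'$ have the same homotopy fiber, so $B\simeq B'$. Then $U\to R$ and $U\to\Omega$ have the same homotopy fiber, so $R\simeq\Omega$. \qed
\end{say}

Since every soft path deforms to one without special points, $U\times^h_RU$ is connected whenever $U$ is. This needs no invertibility and gives the following.

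\begin{cor}\label{pi1.cor}
If $U$ is connected then so is $\arcs(Z\subset\Omega)$, and the constant arcs induce a surjection $\pi_1(U)\to\pi_1\bigl(\arcs(Z\subset\Omega)\bigr)$. \qed
\end{cor}

\section{Cones over rationally connected varieties}\label{sec.cones}

In this section $V\subset\p^N$ is a smooth projective rationally connected variety of positive dimension. We take for $X=\Omega$ its affine cone and set $Z=\{0\}$. Recall that $V$ is simply connected and that a very free rational curve passes through every point \cite[IV.3]{Kol96}.

\begin{thm}\label{cone.thm}
Every long arc in $X$ is invertible, $\arco(0\in X)\to\map(\s^1,U)$ is a weak equivalence, and $\arcs(0\in X)$ is weakly contractible.
\end{thm}

Proof. Fix $x_0\in U$. Near a special point an arc is $t^k$ times an arc in $U$. So it deforms to $t^kx_0$, and then to an arc with $k$ special points of type $tx_0$. A rational curve of degree $e$ in $V$ gives a homogeneous map $g:\C^2\to X$ with $g^{-1}(0)=\{0\}$. The arcs $g(t,c)$ deform $t^eg(1,0)$ to an arc without special points. By Lemma \ref{germ.lem}, $tx_0$ is invertible, and hence so is every long arc.

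This also shows that $\pi_1(U)$ is finite cyclic, generated by the boundary of $tx_0$. So all fibers of $\soft(\bdd;\partial\bdd)\to\map(\s^1,U)$ are equivalent to the fiber over the constant loop $x_0$. We show that this fiber is weakly contractible. That gives the second claim, and then Theorem \ref{crit.thm}(2) gives the third.

Consider families of soft disks whose boundary values do not depend on $s$. Call such a family \emph{null} if it is homotopic, through such families, to one that does not depend on $s$. By fiber transport it is equivalent to keep the boundary values fixed.

Call a soft family $v$ on the square $[-3,3]^2\subset\C$ \emph{prepared} if
\begin{itemize}
\item $v$ is holomorphic on $\dd$ and all its special points lie in $\dd$, and
\item $v=p(t)x_0$ for $|t|\geq2$, where $p$ is a monic polynomial, independent of $s$, with all zeros in $\dd$.
\end{itemize}
The \emph{exterior} of $v$ is the restriction of $v/p$ to $|t|\geq1$. Given a family with boundary value $x_0$, deform it to a holomorphic one by Proposition \ref{soft.prop}, and record the motion of the boundary on the annulus $1\leq|t|\leq2$. This reduces us to proving that prepared families are null.

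\medskip

{\bf Step 1.} \emph{If $v$ is prepared and $t_0\in\dd$, then $v$ is null iff $(t-t_0)v$ is.}

Move $t_0$ inside $\dd$ until it is closer to the unit circle than all the special points of $v$. Make $v$ constant on a small disk around $t_0$, by precomposing it with maps that are homotheties near $t_0$. Then drag $t_0$, together with this small disk, to $\frac52$. The products stay soft throughout. Now cut along $\operatorname{Re}t=\frac94$. On the left we see $v$ times a fixed holomorphic function without zeros. On the right we see a fixed soft disk, which is invertible. The claim follows.

\medskip

{\bf Step 2.} \emph{We may assume that the exterior is as close to $x_0$ as we wish.}

Fix a prepared family $u$. Consider the prepared families that are null iff $u$ is, and let $\mathcal E$ be the set of uniform limits of their exteriors. The exterior of $u$ is joined to the constant $x_0$ by the path of rescalings $t\mapsto(1+\lambda)t$, $0\leq\lambda\leq 1$. We show that membership in $\mathcal E$ is locally constant along this path. An exterior can be perturbed freely away from the unit circle, so only its restriction $\gamma:T\times\s^1\to U$ matters.

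Let $B\subset U$ be a ball and $G:B\times\C\to X$ a holomorphic map that is polynomial in the second variable, with $G(x;0)=x$. Let $T'\subset T$ be closed and $I\subset\s^1$ a closed interval with $\gamma(T'\times I)\subset B$. An \emph{elementary move} replaces $\gamma$ by $G(\gamma;a)$, where $a$ is a small continuous function supported in the interior of $T'\times I$.

Near any point of $U$ there are such maps $G_1,\dots,G_n$ whose initial velocities form a frame. We can take $(1+w)x$ together with lifts of deformations of a very free curve, whose 1-jet at $0$ can be varied freely. By a partition of unity and the inverse function theorem, any two families of loops close to a given one are related by finitely many small elementary moves. So it is enough to realize one move.

Let $v$ be prepared, with $v/p$ close to $\gamma$ on the circle. Choose an open interval $I'$, with closure in the interior of $I$, such that $a$ is supported in $T'\times I'$. In polar coordinates set
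$$
O:=[1-2\delta,1]\times I\quad\mbox{and}\quad O':=(1-\delta,1]\times I'.
$$
Here $\delta$ is so small that $p$ has no zeros on $O$ and $v/p$ maps $T'\times O$ into $B$. Let $\chi$ be a cutoff function on $\bdd$ that equals $1$ near the closure of $O'$ and $0$ near the closure of $\bdd\setminus O$. Fix $t_0\in O'\cap\dd$.

By the theorems of Mergelyan and Runge there are rational functions $r_s(t)$, with poles only at $t_0$ and $\infty$, that approximate $a$ on $\s^1$ and $0$ on $\bdd\setminus O'$ as well as we like. Using a partition of unity we make them continuous in $s$, of bounded degree, and zero unless $s$ is in the interior of $T'$.

For a perturbation $\tilde v$ of $v$, the map $G(\tilde v/p;\chi r)$ is holomorphic away from $t_0$ provided that
$$
\db\tilde v=-p\cdot(\partial_xG)^{-1}\partial_wG\cdot r\,\db\chi.
$$
On the support of $\db\chi$ the function $r$ is arbitrarily small and $\partial_xG$ is close to the identity. So Lemma \ref{dbar.lem} provides $\tilde v$. For $k$ large, define
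$$
v':=(t-t_0)^k\,p\cdot G(\tilde v/p;\chi r)\mbox{ on }T'\times O,\qquad v':=(t-t_0)^k\tilde v\mbox{ elsewhere}.
$$
This family is holomorphic on $\dd$, and $v'/\bigl((t-t_0)^kp\bigr)$ approximates $G(\gamma;a)$ on the circle.

Scale $r$ to $0$ and then deform $\tilde v$ to $v$. This joins $v'$ to $(t-t_0)^kv$ and moves the boundary values only slightly. The homotopy is soft, since inside $O$ the special points lie in $O'\cap\dd$, where all the maps are holomorphic. By Step 1, $v'$ extends to a prepared family that is null iff $v$ is.

\medskip

{\bf Step 3.} \emph{A prepared family whose exterior is close enough to $x_0$ is null.}

Lift a very free curve of degree $e$ to a polynomial map with constant term $x_0$, and let $y_0\in U$ be its leading coefficient. The values of a very free curve at $0$ and $\infty$ can be moved independently, and we can rescale both the map and its variable. So, for $(x,y)\in U\times U$ near $(x_0,y_0)$, there is a holomorphic family of polynomial maps $G(x,y;w):\C\to U$ of degree $e$, with constant term $x$ and leading coefficient $y$. Set $G^*(x,y;w):=w^eG(x,y;1/w)$.

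Choose $\rho_-<\rho<\rho_+<1$ such that $p\neq0$ and $v/p$ is close to $x_0$ on a neighborhood of $|t|\geq\rho_-$. Let $\chi_\pm$ be radial cutoff functions that equal $1$ near $|t|=\rho$ and $0$ near $|t|=\rho_\pm$. For large $k$ set $\omega:=(t/\rho)^k$. For a perturbation $\tilde v$ of $v$ and a map $y(t)$ close to $y_0$, write $x=\tilde v/p$ and define
$$
h:=p\cdot\left\{
\begin{array}{ll}
x&\mbox{for }|t|\leq\rho_-,\\
G(x,y;\chi_-\omega)&\mbox{for }\rho_-\leq|t|\leq\rho,\\
\omega^eG^*(x,y;\chi_+/\omega)&\mbox{for }\rho\leq|t|\leq\rho_+,\\
\omega^ey&\mbox{for }|t|\geq\rho_+.
\end{array}\right.
$$
This is holomorphic on $\C$ provided that
$$
\db x=-(\partial_xG)^{-1}\partial_wG\cdot\omega\,\db\chi_-\quad\mbox{and}\quad
\db y=-(\partial_yG^*)^{-1}\partial_wG^*\cdot\omega^{-1}\db\chi_+.
$$
The right sides have disjoint supports. They tend to $0$ as $k\to\infty$, together with their derivatives in $(x,y)$. So the contraction argument of Lemma \ref{dbar.lem} solves both equations at once. Here $y-y_0$ is a Cauchy transform in a chart around $y_0$, hence $y(\infty)=y_0$.

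The resulting $h$ is a family of polynomial maps $\C\to X$ of degree $D=\deg p+ke$, whose leading coefficient does not depend on $s$. As $\lambda$ goes from $1$ to $0$, the maps $\lambda^Dh(t/\lambda)$ deform it to a fixed monomial. On a large circle, their quotients by $p\omega^e$ stay in a small ball around $y_0$. We make the boundary values constant using a collar in this ball, and then $h$ is null.

On the other hand, in the formula for $h$ we can deform $(\tilde v,y)$ to $(v,y_0)$, and then deform $v$ until it equals $px_0$ for $|t|\geq\rho_-$. No special points appear in this region, since $G$ and $G^*$ have no zeros. In the end $h$ is $v$ with a fixed collar attached. So $v$ is null. \qed

\begin{say}[Zooming]\label{zoom.say}
Let $\mathcal A$ be the Banach algebra of continuous functions on $\bdd$ that are holomorphic on $\dd$, and let $\|\ \|$ be the $L^2$ norm on the circle. For a closed algebraic subset $W\subset\p^N$, let $P_d(W)\subset\mathcal A^{N+1}$ be the set of polynomial maps of degree $\leq d$ and norm $1$ into the cone over $W$. It is compact and semialgebraic, hence a neighborhood retract.

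For $0\neq\xi\in\mathcal A^{N+1}$ and $0<\lambda\leq1$ set $\xi^\lambda(t):=\xi(\lambda t)/\|\xi(\lambda t)\|$. Let $\xi$ range over a compact set of nonzero maps into the cone over $W$. Their orders of vanishing at $0$ are bounded by some $d$. Then $\|\xi(\lambda t)\|\geq c\lambda^d$ for some $c>0$, while the terms of degree $>d$ are $O(\lambda^{d+1})$. So $\xi^\lambda$ approaches $P_d(W)$ uniformly as $\lambda\to0$.
\end{say}

\begin{cor}\label{poly.cor}
For every $d$, the inclusion $P_d(V)\to P_{d'}(V)$ is null-homotopic for $d'\gg d$.
\end{cor}

Proof. By Theorem \ref{cone.thm}, $P_d(V)$ contracts in $\arcs(0\in X)$. Apply $\xi\mapsto\xi^\lambda$ to the contraction, with $\lambda$ small, and retract onto $P_{d'}(V)$. On $P_d(V)$ itself, $\xi\mapsto\xi^\lambda$ is homotopic to the identity. \qed

\section{Rational curves in the fibers of a resolution}\label{sec.rat}

Fix a prime field $\Lambda$. Cohomology means sheaf cohomology with coefficients in $\Lambda$.

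\begin{defn}\label{h.defn}
For a locally closed algebraic subset $Y\subset\p^N$, let $\rat_d(Y)$ be the set of rational maps $\p^1\dashrightarrow Y$ of degree $\leq d$, constants included. We give it the topology of convergence in measure, so bubbles are forgotten in limits.

If $Y$ is projective then $P_d(Y)\to\rat_d(Y)$ is continuous and surjective, hence $\rat_d(Y)$ is compact. In general $\rat_d(Y)=\rat_d(\bar Y)\setminus\rat_d(\bar Y\setminus Y)$ is locally compact, and closed in $\rat_{d+1}(Y)$. Set
$$
h_i(Y):=\varinjlim_d H^i_c\bigl(\rat_d(Y)\bigr)^\vee.
$$
A proper morphism $g:Y\to W$ induces proper maps $\rat_d(Y)\to\rat_{d'}(W)$, as one sees using the closure of its graph. So it induces $g_*:h_*(Y)\to h_*(W)$, and $h_*(Y)$ does not depend on the embedding. For a closed subset $Y'\subset Y$ there is a natural long exact sequence
$$
\cdots\to h_i(Y')\to h_i(Y)\to h_i(Y\setminus Y')\to h_{i-1}(Y')\to\cdots.
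\eqno{(\ref{h.defn}.1)}
$$
For a projective morphism $Y\to W$, let $\rat_d(Y/W)$ and $P_d(Y/W)$ be the unions over $w\in W$ of the spaces $\rat_d(Y_w)$ and $P_d(Y_w)$. Both are proper over $W$.
\end{defn}

\begin{say}[Polynomial and rational maps]\label{compare.say}
The fiber of $P_{d'}\to\rat_{d'}$ over a map of degree $e$ is a sphere of dimension $2(d'-e)+1$. So, for $d'\geq d+i$, the preimage of $\rat_d$ in $P_{d'}$ has the same $H^i$ as $\rat_d$. This preimage contains $P_d$. Hence the inverse systems $\{H^i(P_d)\}_d$ and $\{H^i(\rat_d)\}_d$ are isomorphic as pro-objects. The same holds in the relative case, over any Euclidean open subset of $W$.

In particular, Corollary \ref{poly.cor} shows that $h_*(V)=h_*(\mbox{point})$ for every smooth projective rationally connected $V$.
\end{say}

\begin{lem}\label{leray.lem}
Let $Y\to W$ be a projective morphism such that $h_*(Y_w)=h_*(\mbox{\rm point})$ for every $w\in W$. Let $\pi_d:\rat_d(Y/W)\to W$ be the projection. Then, for every Euclidean open $W'\subset W$, the maps $H^i(W')\to H^i(\pi_d^{-1}W')$ form a pro-isomorphism. The same holds with compact supports.
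\end{lem}

Proof. Let $\mathcal H^i_d$ be the cohomology sheaves of the cone of $\Lambda\to R\pi_{d*}\Lambda$. Their stalks are the reduced cohomology groups of $\rat_d(Y_w)$. They are Zariski constructible, since $\rat_d(Y/W)$ is stratified by the algebraic sets of morphisms of given degree.

Fix $i$ and $d$. The sets where $\mathcal H^i_{d'}\to\mathcal H^i_d$ is nonzero are constructible, decrease with $d'$, and have empty intersection. Since $\C$ is uncountable, they are eventually empty. Now use the Leray spectral sequence. \qed

\begin{defn}\label{acyc.defn}
A projective morphism $g:Y\to W$ is \emph{acyclic over} a constructible set $\Sigma\subset W$ if $h_*(g^{-1}W')\to h_*(W')$ is an isomorphism for every locally closed $W'\subset\Sigma$. It is \emph{acyclic} if this holds for $\Sigma=W$. We use the following repeatedly.
\begin{enumerate}
\item If $g$ is acyclic over finitely many sets then it is acyclic over their union. This follows from (\ref{h.defn}.1).
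\item Let $g':Y'\to Y$ be acyclic over $g^{-1}\Sigma$. Then $g$ is acyclic over $\Sigma$ iff $g\circ g'$ is.
\item If $g$ is bijective over $\Sigma$ then it is a piecewise isomorphism there, hence acyclic over $\Sigma$.
\end{enumerate}
\end{defn}

Lemma \ref{leray.lem} sees only the curves in the fibers. This suffices if the base has few rational curves.

\begin{lem}\label{nonuni.lem}
Let $g:Y\to Q$ be a surjective morphism of smooth projective varieties with rationally connected general fiber. Assume that $Q$ is not uniruled and that $g$ is acyclic over every closed subset $\Sigma\subsetneq Q$. Then $g_*:h_*(Y)\to h_*(Q)$ is an isomorphism.
\end{lem}

Proof. Let $Q'$ run through the dense Zariski open subsets over which $g$ is smooth, and set $Y':=g^{-1}Q'$. By (\ref{h.defn}.1) it is enough to show that $\varinjlim_{Q'}h_*(Y')\to\varinjlim_{Q'}h_*(Q')$ is an isomorphism.

The rational curves of bounded degree in $Q$ lie in a nowhere dense closed subset. So, for fixed $d$ and small $Q'$, we have $\rat_d(Q')=Q'$ and $\rat_d(Y')=\rat_d(Y'/Q')$. Exchanging the limits, our map becomes
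$$
\varinjlim_{Q'}\varinjlim_dH^*_c\bigl(\rat_d(Y'/Q')\bigr)^\vee\to\varinjlim_{Q'}H^*_c(Q')^\vee.
$$
This is an isomorphism by (\ref{compare.say}) and Lemma \ref{leray.lem}. \qed

\begin{thm}\label{acyc.thm}
Let $g:Y\to W$ be a projective surjection between varieties of klt type, whose general fiber is rationally connected (possibly a point). Then $g$ is acyclic.
\end{thm}

Proof. A projective surjection of normal varieties with connected fibers is of \emph{Fano type} if its source carries a klt pair whose log canonical class is relatively anti-ample. Then its general fiber is rationally connected \cite{Zha} and its target is of klt type \cite{Fuj}.

We use induction on $n=\dim Y$, the case $n=0$ being clear.

\medskip

{\bf Step 1.} \emph{Let $(Y',S+\Delta)$ be a plt pair of dimension $n$, where $S$ is a $\q$-Cartier prime divisor. Then every projective log resolution $Y_0\to Y'$ is acyclic over $S$.}

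Let $\Gamma_0$ be the birational transform of $S+\Delta$ plus the reduced exceptional divisor. Run the $(K_{Y_0}+\Gamma_0)$-minimal model program over $Y'$. It passes through $\q$-factorial dlt pairs $(Y_j,\Gamma_j)$ and ends with a small morphism $Y_m\to Y'$; see \cite[1.35--1.37]{Kol13}.

Let $B_j\subset Y_j$ be the preimage of $S$. Its components have coefficient $1$ in $\Gamma_j$, so they are normal and of klt type. The morphism $B_m\to S$ is birational, hence acyclic by induction.

Consider a step $Y_j\to V_j\leftarrow Y_{j+1}$, where the second map is the flip or the identity. By (\ref{acyc.defn}.2) it is enough to show that both maps are acyclic over the preimage of $S$.

Each fiber of these maps over this preimage lies in a single component of $B_j$, respectively $B_{j+1}$. Indeed, if some component is negative on the contracted ray, then it contains all positive dimensional fibers. Otherwise all components are trivial on the ray, because the pull-back of $S$ is. Then a component contains every fiber that it meets.

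Let $D$ be a component of $B_j$ and $D\to D'\to V_j$ the Stein factorization. By adjunction $D\to D'$ is of Fano type, hence acyclic by induction. In the case of a flip, the birational transform $D^+\subset Y_{j+1}$ maps birationally to $D'$, and this map is acyclic by induction too. Over the set of points whose whole fiber lies in $D$, or in $D^+$, the map $D'\to V_j$ is bijective. We conclude by (\ref{acyc.defn}.1--3).

\medskip

{\bf Step 2.} \emph{Let $Y\to W$ be of Fano type and $W'\subsetneq W$ a closed subvariety. After shrinking $W$ around the generic point of $W'$, there is a birational model $Y'$ of $Y$, projective over $W$, and a $\q$-factorial plt pair $(Y',S+\Delta')$ such that $S$ is the preimage of $W'$ and $S\to W'$ is of Fano type.}

This is a standard construction. We may assume that $W$ is affine and $W'$ is smooth. Let $(Y,\Delta)$ be klt with $-(K_Y+\Delta)$ ample. Take a log resolution $\mu:\tilde Y\to Y$ on which the ideal of $W'$ becomes $\mathcal O(-F)$. We may assume that every component of $F$ dominates $W'$. Write $K_{\tilde Y}+\tilde\Delta=\mu^*(K_Y+\Delta)$.

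Choose a small, general, effective $G$, supported on $F$ and the exceptional divisors, such that $-\mu^*(K_Y+\Delta)-G$ is ample. For a suitable $c>0$, exactly one component $S$ of $\tilde\Delta+G+cF$ has coefficient $1$ and the others have smaller coefficients. This $S$ is a component of $F$. Since $-F$ is free, $-\mu^*(K_Y+\Delta)-G-cF$ is ample. Add a general member of it and push forward. We get an lc pair $(Y,\Theta)$ with $K_Y+\Theta\sim_\q0$ whose only lc place is $S$.

Apply \cite[1.4.3]{BCHM} to the klt boundary $(1-\epsilon)\Theta+\epsilon\Delta$. This gives a $\q$-factorial model of Fano type that contains $S$ and has no other exceptional divisor over $Y$. On it, run the $(-S)$-minimal model program over $W$ \cite[1.3.2]{BCHM}. As $S$ is vertical, the program ends with a model $Y'$ of Fano type on which $-S$ is nef. It does not contract $S$, which is positive on all the rays used. Since $-S$ is nef, $S$ contains every fiber that it meets. So $S$ is the preimage of $W'$.

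The birational transform $\Theta'$ of the crepant pull-back of $\Theta$ is plt. Choose a klt boundary $bS+\Delta_0$ on $Y'$, with $S\not\subset\Delta_0$, such that $-(K_{Y'}+bS+\Delta_0)$ is ample. Then $-(K_{Y'}+S+\Delta_0)$ is also ample. Thus $S+\Delta':=(1-\epsilon)\Theta'+\epsilon(S+\Delta_0)$ is plt with anti-ample log canonical class, and adjunction gives the claim.

\medskip

{\bf Step 3.} \emph{If $Y$ is smooth and birational over $W$ to a morphism of Fano type, then $g$ is acyclic over every closed $\Sigma\subsetneq W$.}

By Noetherian induction it is enough to treat a dense open subset of a given subvariety $W'\subsetneq W$. Take $Y'$ as in Step 2. By induction $Y'\to W$ is acyclic over $W'$. Choose a composite of smooth blow-ups $\tilde Y\to Y$ such that $\tilde Y\to Y'$ is a log resolution. A smooth blow-up is acyclic, by induction applied to its exceptional divisors. Now use Step 1 and (\ref{acyc.defn}.2).

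The identity map of a variety of klt type is of Fano type. So resolutions of $n$-dimensional varieties of klt type are acyclic. From now on we may assume that $Y$ is smooth and $\dim W<n$.

\medskip

{\bf Step 4.} \emph{The morphism $g$ is acyclic over every closed $\Sigma\subsetneq W$.}

By \cite[1.3.3]{BCHM}, $Y$ is birational over $W$ to a Mori fiber space with base $W_1$. After blowing up we may assume that $Y\to W_1$ is a morphism, and Step 3 applies to it. The general fiber of $W_1\to W$ is rationally connected, so this map is acyclic by induction.

\medskip

{\bf Step 5.} It remains to treat a dense open subset of $W$, so we may change models. We arrange that $Y$ and $W$ are smooth and projective, and that the maximal rationally connected fibration $W\to Q$ is a morphism to a smooth projective variety. By \cite{GHS}, $Q$ is not uniruled and the general fiber of $Y\to Q$ is rationally connected.

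Step 4 and Lemma \ref{nonuni.lem} give $h_*(Y)\cong h_*(Q)$, and $h_*(W)\cong h_*(Q)$ by induction. So $g_*:h_*(Y)\to h_*(W)$ is an isomorphism. By Step 4 and (\ref{h.defn}.1), the same holds over every dense open subset of $W$. \qed

\section{Nondegenerate arcs}\label{sec.nondeg}

To pass from compact sets of arcs to singular homology we need an extension lemma. Its proof adapts Drinfeld's construction of local models of arc spaces \cite{Dri}.

\begin{lem}\label{ext.lem}
Let $\mathcal K$ be a compact subset of a metric space. Let $f_\kappa:\bdd\to\Omega$, $\kappa\in\mathcal K$, be a continuous family of maps that are holomorphic on $\dd$ and not contained in $Z$. Then its restriction to $|t|\leq\frac12$ extends to such a family over a neighborhood of $\mathcal K$.
\end{lem}

Proof. Let $X\subset\C^{n+c}$ have dimension $n$ and fix $\kappa$. Choose $p=(p_1,\dots,p_c)$ in the ideal of $X$ and coordinates $(x,y)\in\C^n\times\C^c$ such that $\delta:=\det(\partial p/\partial y)$ does not vanish identically along $f_\kappa$. Choose $r\in(\frac12,1)$ such that $\delta\circ f_\kappa$ has no zeros on $|t|=r$.

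Let $\mathcal M$ be the space of continuous maps $f:\{|t|\leq r\}\to\Omega$, holomorphic inside, such that $\delta\circ f$ has no zeros on the boundary. We claim that $\mathcal M$ is an absolute neighborhood retract. This is a local question \cite{Han}, so fix $f_1=(x_1,y_1)\in\mathcal M$. Near the boundary values of $f_1$, the variety $X$ coincides with $(p=0)$. So near $f_1$ the space $\mathcal M$ is defined by $p(f)=0$.

Let $q_1$ be the monic polynomial with the same zeros as $\delta\circ f_1$, and let $d$ be its degree. Write $y_1=\bar y_1+q_1v$ with $\deg\bar y_1<d$. Consider triples $(q,x,\bar y)$ near $(q_1,x_1,\bar y_1)$, with $q$ monic of degree $d$ and $\deg\bar y<d$. Set $y^\sharp:=\bar y+qv$ and $C:=(\partial p/\partial y)(x,y^\sharp)$. Impose the conditions
$$
q\mid\det C\quad\mbox{and}\quad q^2\mid\operatorname{adj}(C)\,p(x,y^\sharp).
\eqno{(\ref{ext.lem}.1)}
$$
Then $\det C/q$ is a unit. After multiplication by $\operatorname{adj}(C)/q^2$, the equation $p(x,y^\sharp+qw)=0$ reads
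$$
q^{-2}\operatorname{adj}(C)\,p(x,y^\sharp)+(\det C/q)\,w+O(w^2)=0.
$$
By the implicit function theorem it has a unique small solution $w$. Conversely, every $(x,y)\in\mathcal M$ near $f_1$ comes from a unique such triple: $q$ records the zeros of $\delta(x,y)$, and $\bar y$ is the remainder of $y$ modulo $q$.

The conditions (\ref{ext.lem}.1) are analytic and involve only $q$, $\bar y$ and the remainder of $x$ modulo $q^2$. So $\mathcal M$ is locally the product of a finite dimensional analytic set and a Banach ball. This proves the claim.

Cover $\mathcal K$ by compact sets $\mathcal K_1,\dots,\mathcal K_l$ over which the family lies in such spaces $\mathcal M_i$, with radii $r_1\geq\dots\geq r_l$. Suppose that, on the disk of radius $r_{i-1}$, the family is extended to $\mathcal K\cup N$, where $N$ is a closed neighborhood of $\mathcal K_1\cup\dots\cup\mathcal K_{i-1}$. Restricted to radius $r_i$, it takes values in $\mathcal M_i$ near $\mathcal K_i$. So it extends further over a closed neighborhood of $\mathcal K_i$. We conclude by induction on $i$. \qed

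\begin{say}[Proof of Theorem \ref{nondeg.thm}]
Let $\Omega'\subset\Omega$ be open. By rescaling, the space of nondegenerate arcs with center in $\Omega'$ is weakly equivalent to $\arcs(Z\subset\Omega')$. A map is a weak equivalence if it is one over each member of a basis of open sets \cite[Thm.~6]{McC}. So we may assume that $\Omega$ is contractible, and we must show that $R:=\arcs(Z\subset\Omega)$ is weakly contractible.

Let $\pi:Y\to X$ be a resolution, obtained by blowing up an ideal $(g_0,\dots,g_N)$ whose zero set lies in $Z$. Since $X$ is normal, $U$ is connected. By Corollary \ref{pi1.cor}, $R$ is connected and $\pi_1(U)\to\pi_1(R)$ is surjective.

A small loop around a divisor in $\pi^{-1}(Z)$ bounds a long arc $f$. The arcs $t\mapsto f(t_0+\epsilon t)$ for $t_0\in\bdd$ contract this loop in $R$. Hence $\pi_1(R)$ is a quotient of $\pi_1(\pi^{-1}\Omega)$. Resolving an analytic space of klt type does not change its fundamental group \cite{Tak}. So $R$ is simply connected.

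It remains to show that $\tilde H_*(R,\Lambda)=0$ for every prime field $\Lambda$. Let $f:T\to R$ be a family and $\alpha$ a reduced cycle on $T$. Let $\hat Y\subset X\times\C^{N+1}$ be the relative affine cone over $Y\subset X\times\p^N$, with coordinates $(x,\xi)$. It is an affine variety, smooth where $\xi\neq0$. The arc $f_s$ lifts to $\hat Y$ by setting $\xi_s:=(g_0,\dots,g_N)\circ f_s$. Using (\ref{zoom.say}), define
$$
\iota_\lambda(s):=\bigl(f_s(\lambda t),\xi_s^\lambda(t)\bigr)\quad\mbox{for }0<\lambda\leq1.
$$
These are maps from $T$ to a Banach space $\mathbb B=\mathcal A^k$. For some $d$, they approach a compact subset of $P_d(Y/X)|_\Omega$ as $\lambda\to0$.

By Theorem \ref{acyc.thm}, $\pi$ is acyclic. By Lemma \ref{leray.lem} and (\ref{compare.say}), the reduced cohomology groups of the spaces $P_d(Y/X)|_\Omega$ are pro-zero. These spaces are locally triangulable, so every reduced cycle in one of them bounds in a later one.

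Let $\sigma$ be a neighborhood retraction in $\mathbb B$ onto $P_d(Y/X)$ and fix a small $\lambda_0$. Then $\sigma\iota_{\lambda_0}(\alpha)$ bounds a chain in some $P_{d'}(Y/X)|_\Omega$. Let $\mathcal K\subset\mathbb B$ be the closure of the union of the support of this chain, of all the $\iota_\lambda(T)$, and of the $\sigma\iota_\lambda(T)$ for $\lambda\leq\lambda_0$. This is a compact set of disks in $\hat Y$ that lie over $\Omega$ and have $\xi\not\equiv0$. The distance between $\iota_\lambda$ and $\sigma\iota_\lambda$ tends to $0$. So $\iota_1(\alpha)$ bounds in every neighborhood of $\mathcal K$ in $\mathbb B$.

Some disks in $\mathcal K$ may lie over $Z$. We push them off, all at once. Let $\varphi$ be a spray as in (\ref{spray.say}) for $(\xi=0)\subset\hat Y$, and let $F\neq0$ be a regular function on $X$ that vanishes on $Z$. Fix a small $\epsilon>0$. For $\kappa\in\mathcal K$, the function
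$$
F_\kappa(t,w):=F\bigl(\varphi(w,\kappa(t))\bigr),\qquad|t|\leq1,\ |w_j|\leq\epsilon,
$$
is not identically zero, because $\partial_w\varphi$ is surjective where $\xi\neq0$. Set $w^{(l)}(t):=\epsilon\,(t^l,t^{l^2},\dots,t^{l^m})$.

We claim that, for large $l$, none of the functions $F_\kappa\bigl(t,w^{(l)}(t)\bigr)$ is identically zero. Otherwise, pass to a limit $\kappa$ of counterexamples. The curves $\bigl(t,w^{(l)}(t)\bigr)$ with $|t|=1$ become dense in the torus $|t|=1$, $|w_j|=\epsilon$. So $F_\kappa$ vanishes on this torus, and hence everywhere, a contradiction.

Projecting $\varphi\bigl(w^{(l)}(t),\kappa(t)\bigr)$ to $X$ gives a family of disks in $\Omega$, none contained in $Z$. By Lemma \ref{ext.lem} and rescaling, we get a map from a neighborhood of $\mathcal K$ to $R$. If $\epsilon$ was chosen small enough, its composite with $\iota_1$ is homotopic to $f$. So $f(\alpha)$ bounds in $R$. \qed
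\end{say}

\section{Inverting arcs}\label{sec.inv}

We use the following result; see also \cite[Cor.~6.2]{CT}.

\begin{thm}\label{xu.thm}\cite[Thm.~1.1]{Xu}
Let $V$ be a klt Fano variety of positive dimension. Then there is a nonconstant morphism $f$ from $\p^1$ to the smooth locus of $V$ such that $f^*T_V$ is globally generated. \qed
\end{thm}

A \emph{Koll\'ar component} over a klt point $(b\in W)$ is given by a projective birational morphism $W'\to W$ that is an isomorphism away from $b$. The fiber over $b$ is required to be a prime divisor $F$, with $(W',F)$ plt and $-F$ relatively ample.

\begin{lem}\label{wedge.lem}
Let $F\subset W'$ be a Koll\'ar component over a klt point $(b\in W)$ of dimension $\geq2$. For general $y\in F$ there is a holomorphic germ $g:(\C^2,0)\to(W,b)$ such that
\begin{enumerate}
\item $g$ maps the complement of the origin to the smooth locus of $W\setminus\{b\}$, and
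\item the lift of $t\mapsto g(t,0)$ to $W'$ has center $y$.
\end{enumerate}
\end{lem}

Proof. Take $W$ affine. Let $I_k$ be the ideal of functions of order $\geq k$ along $F$, and set
$$
\mathcal W:=\operatorname{Spec}\textstyle\bigoplus_{k\in\z}I_k\tau^{-k}\to\mathbb A^1_\tau.
$$
This is a flat family with a $\C^*$-action for which $\tau$ has weight $-1$. Its fibers over $\tau\neq0$ are copies of $W$. The central fiber $C$ is the orbifold cone over $F$. It is klt, and the projective cone $\bar C:=\bigl((C\times\mathbb A^1)\setminus\{0\}\bigr)/\C^*$, where $\mathbb A^1$ has weight $1$, is a klt Fano variety; see \cite[Secs.~2--3]{LX}. The action defining $\bar C$ is free in codimension $1$.

Take a free curve $f:\p^1\to\bar C$ as in Theorem \ref{xu.thm}. After a general deformation it passes through a general point and avoids any given subset of codimension $\geq2$ \cite[II.3.7]{Kol96}. We make it avoid the vertex and the images of the points with nontrivial stabilizer. Lifting $f$ to $C\times\mathbb A^1$ and projecting to $C$ gives
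$$
\Phi:\C^2\setminus\{0\}\to C_{\rm reg}\setminus\{0\}\quad\mbox{with}\quad\Phi(\lambda z)=\lambda^e\cdot\Phi(z)
$$
for some $e>0$. We may assume that $\Phi(1,0)$ lies over $y$. The bundle $\Phi^*T_C$ descends to a bundle $\mathcal T$ on $\p^1$, and $\mathcal T\oplus\mathcal O(e)$ is an extension of $f^*T_{\bar C}$ by $\mathcal O$. So $H^1(\p^1,\mathcal T(k))=0$ for $k\geq0$.

Let $\sigma$ be a variable of weight $-1$. We extend $\Phi$ to an equivariant map
$$
\bigl(\C^2\setminus\{0\}\bigr)\times\operatorname{Spf}\C[[\sigma]]\to\mathcal W\quad\mbox{with}\quad\tau=\sigma^e.
$$
Since $\mathcal W\to\mathbb A^1$ is smooth along the image of $\Phi$, the obstruction in order $k$ lies in $H^1(\p^1,\mathcal T(k))=0$. So the extension exists.

Choose functions $h_i\in I_{k_i}$, with $k_i>0$, such that $\tau$ and the $h_i\tau^{-k_i}$ generate the coordinate ring of $\mathcal W$. The pull-back of $h_i\tau^{-k_i}$ is $\sum_k\sigma^kP_{ik}(z)$, where $P_{ik}$ is a homogeneous polynomial of degree $ek_i+k$. So $h_i\mapsto\sum_kP_{ik}(z)$ defines a formal map $(\C^2,0)\to(W,b)$. By Artin approximation \cite{Art68} there is a convergent map $g$ with $h_i\circ g=P_{i0}+(\mbox{higher terms})$.

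View $g(\sigma z)$ as a point of the fiber of $\mathcal W$ over $\tau=\sigma^e$. Its coordinates are $\sigma^{-ek_i}h_i\bigl(g(\sigma z)\bigr)$. So it converges to $\Phi(z)$ as $\sigma\to0$, uniformly for $|z|=1$. This gives (2). It also gives (1), since the smooth locus of $\mathcal W\to\mathbb A^1$ is open and $\Phi(z)\neq0$. \qed

\begin{say}[Proof of Theorem \ref{inv.thm}]
Let $(X,\Delta)$ be klt and let $Y_0\to X$ be a projective log resolution. Let $\Gamma_0$ be the birational transform of $\Delta$ plus the reduced exceptional divisor. The $(K_{Y_0}+\Gamma_0)$-minimal model program
$$
Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_m\to X
$$
ends with a small morphism \cite[1.35--1.37]{Kol13}. Let $Z_j\subset Y_j$ be the preimage of $Z$. Call a germ of a nondegenerate arc invertible if its restriction to a small disk is. We prove the following by descending induction on $j$.

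\medskip

$(*_j)$ \emph{Every germ of a nondegenerate arc in $\Omega$ that lifts to the smooth locus of $Y_j$ is invertible.}

\medskip

Since $Y_0\to X$ can be chosen to be an isomorphism over a dense open set, which any germ meets after a small deformation by a spray, every germ deforms to one that lifts to $Y_0$. So $(*_0)$ and Lemma \ref{germ.lem} imply the theorem.

Translate a germ as in $(*_j)$ generically, in local coordinates on $Y_j$. The new disk meets $Z_j$ only at general points of its divisorial components, and transversally. Call a small disk transversal to such a divisor, at a general point over $\Omega$, a \emph{meridian}. By Lemma \ref{germ.lem}, $(*_j)$ holds iff all meridians on $Y_j$ are invertible.

Since $Z$ has codimension $\geq2$, there are no meridians on $Y_m$. A flip does not change them. So let $Y_j\to Y_{j+1}$ contract a divisor $E\subset Z_j$ onto $B$, and assume $(*_{j+1})$. Invertibility of a meridian is locally constant along $E$. So it is enough to check it at a dense set of points.

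The pair $(Y_j,E)$ is plt and $-E$ is relatively ample. Near a general point $b\in B$, choose a map $Y_{j+1}\to\mathbb A^{\dim B}$ that is \'etale on $B$, and let $W$ be a general fiber. By Bertini's theorem, we may take $b\in W$ such that $(b\in W)$ is klt and the fiber $F$ of $E$ over $b$ is a Koll\'ar component. Smooth points of the complete intersection $W$ are smooth points of $Y_{j+1}$.

Let $y\in F$ be a general point over $\Omega$ and take $g$ as in Lemma \ref{wedge.lem}. The small disk $g(t,0)$ deforms to the disks $g(t,c)$, which lie in the smooth locus of $Y_{j+1}$ for $c\neq0$. So it is invertible by $(*_{j+1})$ and Lemma \ref{germ.lem}.

On the other hand, its lift to $Y_j$ meets $E$ at $y$. So it also deforms to a disk that meets $E$ transversally, in a nonempty set of points near $y$. By Lemma \ref{germ.lem} the meridians near $y$ are invertible. \qed
\end{say}

\section{Proofs of the main results}\label{sec.end}

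\begin{say}[Proof of Theorem \ref{main.thm}]
If $X$ is affine, combine Theorems \ref{crit.thm}, \ref{nondeg.thm} and \ref{inv.thm}.

In general there is a torsor $\tilde X\to X$ under a vector bundle such that $\tilde X$ is affine \cite{Jou}. It is again of klt type. Let $\tilde Z$ and $\tilde\Omega$ be the preimages of $Z$ and $\Omega$.

The fibers of $\arco(\tilde Z\subset\tilde\Omega)\to\arco(Z\subset\Omega)$ are affine spaces, and this map has local sections. Indeed, the graph of an arc has a Stein neighborhood in $\C\times\Omega$ \cite{Siu}, and there the torsor has a holomorphic section. A partition of unity gives a global section, and linear homotopies in the fibers show that the map is a homotopy equivalence. The same holds for $\topo$. This reduces the theorem to the affine case. \qed
\end{say}

\begin{say}[Proof of Corollary \ref{stein.cor}]
Let $\Omega_0\subset X=\C^3/\{\pm1\}$ be the image of the unit ball. Then $\pi_1(\Omega_0\setminus\{0\})=\langle g\mid g^2\rangle$ has 2 conjugacy classes.

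Inside $X$, attach to $\Omega_0$ a short 1-handle, which adds a free generator $x$. A loop on the new boundary that represents $gxg^{-1}x^{-2}$ is contractible in the complement. By general position it bounds an embedded disk there, and we attach a 2-handle along this disk.

In complex dimension $n\geq3$, a handle of index $\leq n$ attached to a strongly pseudoconvex domain can be isotoped and thinned so that the union is strongly pseudoconvex \cite{Eli}; see also \cite{FK,FS}. Let $\Omega_1$ be the resulting domain. Its preimage in $\C^3$ is pseudoconvex, so $\Omega_1$ is Stein.

Since $\Omega_0$ is contractible, $\Omega_1$ is homotopy equivalent to a circle with a 2-cell attached by $x^{-1}$. So $\Omega_1$ is contractible. However,
$$
\pi_1\bigl(\Omega_1\setminus\{0\}\bigr)=\langle g,x\mid g^2=1,\ gxg^{-1}=x^2\rangle
$$
is the symmetric group on 3 letters, which has 3 conjugacy classes. Now apply Theorem \ref{main.thm}. \qed
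\end{say}

\section{Open problems}\label{sec.prob}

\subsection*{Other singularities}{\ }

Theorem \ref{cone.thm} applies to every cone over a smooth rationally connected variety, and such cones need not be of klt type. By Example \ref{basic.exmp}, the h-principle fails for some log canonical singularities.

\begin{prob}
Characterize the isolated singularities for which the space of long arcs is weakly equivalent to the free loop space of the link.
\end{prob}

\subsection*{Arcs with few special points}{\ }

Our proof gives no bound on how often the arcs in a family must pass through the singular point. At the other extreme are the short arcs of \cite{KN}.

\begin{prob}
Let $(0\in X)$ be an isolated log terminal singularity. How many special points are needed to represent all classes in $H_i\bigl(\map(\s^1,L)\bigr)$ by families of arcs? What is the homotopy type of the space of short arcs?
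\end{prob}

\end{document}
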